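\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bW}{\mathbb W}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rs}{\mathord{\restriction}}
\newcommand{\eps}{\varepsilon}

\title{Compactness can fail for two-cardinal models\\ with size continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Eubulides noticed that one grain never turns a non-heap into a heap, although enough grains do. A nonstandard model of arithmetic can draw the line. There, `differing by finitely many grains' is an equivalence relation, and it separates $0$ from every nonstandard number. We build a universe of sets in which certain models of size continuum cannot draw such a line without contradiction. These models therefore contain no nonstandard numbers, and the compactness theorem fails for them.

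A \emph{$(\lambda,\mu)$-model} is a structure of size $\lambda$ in which a distinguished predicate $U$ has size $\mu$. The pair $(\lambda,\mu)$ is \emph{$\aleph_0$-compact} if a countable first order theory has a $(\lambda,\mu)$-model whenever each of its finite subsets does. The logic $L(Q_\alpha)$, introduced by Mostowski \cite{Mo}, adds to first order logic the quantifier `there exist at least $\aleph_\alpha$ many'. Fuhrken \cite{Fu} proved that $L(Q_1)$ is countably compact, Vaught \cite{Va} proved that it is axiomatizable, and Keisler \cite{Ke} gave explicit axioms and a Henkin-style completeness proof. Under the continuum hypothesis, Chang's two-cardinal theorem \cite{Ch} carries all of this over to $L(Q_2)$. Whether ZFC alone proves that $L(Q_2)$ is countably compact, or axiomatizable, is a question left over from that period; see \cite{Sc,ShVa} for background.

Baldwin and Laskowski \cite{BL} extend Henkin's method to models of size continuum. From the consistency of finite commitments they obtain atomic models and Shelah's transfer $(\aleph_\omega,\aleph_0)\to(2^{\aleph_0},\aleph_0)$, and they point out the link with compactness for generalized quantifiers. The strongest result of this kind would be a completeness theorem for the quantifier `there exist continuum many', such as Keisler's theorem provides when $2^{\aleph_0}=\aleph_1$. We show that there need not be one when $2^{\aleph_0}=\aleph_2$. This answers both questions about $L(Q_2)$.

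\begin{ThmA}
If $\kappa$ is inaccessible, there is a forcing extension in which $\kappa=\aleph_2=2^{\aleph_0}$ and the following hold.
\begin{enumerate}
\item Some first order sentence has an $(\aleph_2,\aleph_1)$-model, and in every such model of it a distinguished copy of arithmetic is standard.
\item The pair $(\aleph_2,\aleph_1)$ is not $\aleph_0$-compact.
\item $L(Q_2)$ is not countably compact.
\item The set of valid sentences of $L(Q_2)$ is $\Pi^1_1$-hard, so it is not recursively enumerable.
\end{enumerate}
Each of these four statements is equiconsistent with the existence of an inaccessible cardinal.
\end{ThmA}

A second construction reaches the successor of every uncountable regular cardinal.

\begin{ThmB}
Let $\mu$ be regular and uncountable, and let $\kappa>\mu$ be Mahlo. There is a forcing extension, preserving the cardinals up to $\mu$, in which $\kappa=\mu^+=2^{\aleph_0}$ and statements 1--4 hold for the pair $(\mu^+,\mu)$ and the quantifier `there exist at least $\mu^+$ many'.
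\end{ThmB}

The closest earlier results are the following. Mitchell \cite{Mi} showed that the transfer $(\aleph_1,\aleph_0)\to(\aleph_2,\aleph_1)$ can fail. His counterexample is a single sentence, so it does not decide compactness. Shelah proved that $(\lambda,\mu)$ is $\aleph_0$-compact when $\mu^{\aleph_0}=\mu$ \cite{Sh8}, and he forced incompactness for pairs $(\aleph_n,\aleph_0)$ with a wider gap \cite{Sh604}. Shelah and V\"a\"an\"anen \cite{ShVa} obtained from this an incompact logic with two cardinality quantifiers. In \cite{Sh824} Shelah studied pairs $(\mu^+,\mu)$, for singular $\mu$, with incompactness as the goal.

Our first forcing is a modification of Mitchell's, in the form given to it by Abraham \cite{Ab}. Lemma~\ref{main}(2) is a case of Hamkins' approximation property \cite{Ha}, and the argument against long chains is Kunen's \cite{Ku}. As we recall, unpublished notes of Jensen obtain the failure of transfer from an inaccessible, and we claim no novelty for the division into cases in Proposition~\ref{standard}. The new ingredients are the real-valued objects of Definitions~\ref{BK} and~\ref{BE}, and the use of connectedness to add them without adding their discrete counterparts.

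Section~2 is an overview. Section~3 isolates three combinatorial properties that together yield statement~1. Section~4 defines the forcing, and Section~5 proves that it has these properties. The remaining sections contain applications. Section~6 completes the proof of Theorem~A and draws a consequence for atomic models. Section~7 proves Theorem~B.

\section{General strategy}

We look for an object that exists to every finite accuracy but does not exist exactly. The exact object is a family of $\aleph_2$ functions $\omega_1\to\{0,1\}$ having only $\aleph_1$ restrictions to each countable ordinal. The approximate object takes values in $[0,1]$, and has only $\aleph_1$ restrictions up to any given error. A first order sentence can assert that accuracy $1/n$ is achieved for every $n$ in a copy of arithmetic. At a nonstandard $n$, the approximate object becomes an exact one.

So the forcing must add the approximate object and no exact one. Mitchell's forcing avoids new branches through old trees by letting a Cohen real choose between any two conflicting decisions. We cannot permit arbitrary choices, since our functions must stay uniformly close to the ground model. However, $[0,1]$ is connected. If two conditions make opposite decisions, then by bisection so do two conditions that are as close as we please. Infinitely many choices of this kind, with errors tending to zero, fit into one condition. As in \cite{BL}, the construction has $\omega$ steps, each step meets finitely many demands, and the essential step is a {\bf Splitting}.

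Throughout, $\|\cdot\|$ is the supremum norm, and a condition \emph{extends} another when it gives more information.

\section{Desirable properties of the universe}

\subsection{Trees, chains and blurred families}

\begin{Definition}\label{BK}
A \emph{blurred Kurepa family} is a sequence $\langle f_\beta:\beta<\omega_2\rangle$ of functions from $\omega_1$ to $[0,1]$ with the following two properties.
\begin{itemize}
\item For $\beta\ne\gamma$ there is $\xi$ with $|f_\beta(\xi)-f_\gamma(\xi)|=1$.
\item For all $\xi<\omega_1$ and $\eps>0$, the set $\{f_\beta\rs\xi:\beta<\omega_2\}$ is covered by $\aleph_1$ sets of diameter at most $\eps$.
\end{itemize}
\end{Definition}

We want a universe with three properties.
\begin{itemize}
\item {\bf Blurred family:} There is a blurred Kurepa family.
\item {\bf No wide trees:} No tree of height $\omega_1$ and size $\aleph_1$ has $\aleph_2$ cofinal branches.
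\item {\bf No long chains:} If $I$ is a linear order of size at most $\aleph_1$, there is no sequence $\langle h_\gamma:\gamma<\omega_2\rangle$ in $I^\omega$ such that $\gamma<\gamma'$ implies $h_\gamma(k)<h_{\gamma'}(k)$ for all but finitely many $k$.
\end{itemize}

\subsection{A sentence that omits the nonstandard numbers}

The vocabulary has a binary relation $<$, predicates $U$ and $N$, separate symbols for arithmetic on $N$, and functions $e,h,g,c$. The variables $u,v$ range over $U$, and $n$ ranges over $N$. Let $\Psi$ be the conjunction of the following statements.
\begin{enumerate}
\item[(a)] $<$ linearly orders the universe, $U$ is nonempty and has no largest element, and $N$ is the nonnegative part of a discretely ordered ring.
\item[(b)] For each $x$, the map $y\mapsto e(x,y)$ is an injection of $\{y:y<x\}$ into $U$.
\item[(c)] $h(x,u)\in U$. If $x<y$, then $h(x,u)<h(y,u)$ for all sufficiently large $u$.
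\item[(d)] $g(n,x,u)\in N$. If $x\ne y$, then for each $n$ there is $u$ with $|g(n,x,u)-g(n,y,u)|\ge n$.
\item[(e)] $c(n,x,u)\in U$. If $c(n,x,u)=c(n,y,u)$, then $|g(n,x,v)-g(n,y,v)|\le1$ for all $v<u$.
\end{enumerate}

\begin{Proposition}\label{standard}
If {\bf Blurred family} holds, then $\Psi$ has an $(\aleph_2,\aleph_1)$-model. If {\bf No wide trees} and {\bf No long chains} hold, then $N$ is standard in every $(\aleph_2,\aleph_1)$-model of $\Psi$.
\end{Proposition}

\begin{proof}
For the first claim take the universe $\omega_2$, with $U=\omega_1$ and $N=\omega$. A function $e$ exists trivially. So does $h$, since any $\aleph_1$ functions from $\omega_1$ to $\omega_1$ are eventually dominated by a single one. Put $g(n,\beta,\xi)=\lfloor nf_\beta(\xi)\rfloor$. For each $n$ and $\xi$, fix a cover of $\{f_\beta\rs\xi:\beta<\omega_2\}$ by $\aleph_1$ sets of diameter at most $1/(n+1)$. Let $c(n,\beta,\xi)$ be the index of a set containing $f_\beta\rs\xi$. Then (d) and (e) hold.

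Now suppose that an $(\aleph_2,\aleph_1)$-model of $\Psi$ has a nonstandard $n\in N$. By (b), the order $<$ has cofinality $\omega_2$. The cofinality of $U$ is $\omega$ or $\omega_1$.

Suppose that $\langle u_k:k<\omega\rangle$ is increasing and cofinal in $U$. As $x$ runs through an increasing $\omega_2$-sequence, the functions $k\mapsto h(x,u_k)$ form a long chain in $U^\omega$, by (c). This is a contradiction.

Suppose instead that $\langle u_i:i<\omega_1\rangle$ is increasing and cofinal in $U$. Write $x\sim_i y$ if there is a \emph{standard} $k$ such that
\[
|g(n,x,v)-g(n,y,v)|\le k\qquad\text{for all }v<u_i .
\]
This is an equivalence relation, and by (e) it has at most $\aleph_1$ classes. For $i<j$ the relation $\sim_j$ refines $\sim_i$. Hence the pairs $(i,C)$, with $C$ a class of $\sim_i$, form a tree of height $\omega_1$ and size $\aleph_1$. Each $x$ determines a cofinal branch. Since $n$ is nonstandard, (d) shows that these $\aleph_2$ branches are distinct. This is again a contradiction.
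\end{proof}

\section{Commitments via Cohen names}

Fix an inaccessible cardinal $\kappa$. Let $\bA$ be the forcing of finite partial functions from $\kappa\times\omega$ to $2$. Let $\bA_\alpha$ consist of those with domain inside $\alpha\times\omega$, and let $p\rs\alpha$ be the part of $p$ in $\bA_\alpha$. We write $A$ and $A_\alpha$ for the generic filters, and we use only nice names for reals. We shall often use the fact that if $p$ forces an absolute statement about $\bA_\alpha$-names, then so does $p\rs\alpha$.

A \emph{place} is an element $(\beta,\xi)$ of $\kappa\times\omega_1$. It lies in \emph{row} $\beta$.

\begin{Definition}
A \emph{term} is a function $q$ on a countable set of places such that:
\begin{itemize}
\item $q(\beta,\xi)$ is an $\bA_{\beta+1}$-name for an element of $[0,1]$;
\item for each $\beta$, it is forced that the row $\xi\mapsto q(\beta,\xi)$ is a uniform limit of $[0,1]$-valued functions that lie in $V$.
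\end{itemize}
A \emph{commitment} is a pair $(p,q)$, where $p\in\bA$ and $q$ is a term. We call $p$ its \emph{Cohen part}. The commitment $(p',q')$ \emph{extends} $(p,q)$ if $p'\supseteq p$, $\dom q'\supseteq\dom q$, and $p'\Vdash_{\bA}q'(i)=q(i)$ for all $i\in\dom q$. Let $\bM$ be the resulting forcing.
\end{Definition}

Without the demand about uniform limits, $\bM$ would be a version of Mitchell's forcing. Restrictions of terms are terms, and so is the union of two terms with disjoint domains. We regard a function in $V$ from a countable set of places to $[0,1]$ as a term.

The \emph{support} of $(p,q)$ is the countable set of first coordinates occurring in $\dom p\cup\dom q$. Let $\bM_\alpha$ be the set of commitments with support inside $\alpha$. For $m=(p,q)$, let $m\rs\alpha\in\bM_\alpha$ consist of $p\rs\alpha$ and the rows of $q$ below $\alpha$. If $m'$ extends $m$, then $m'\rs\alpha$ extends $m\rs\alpha$.

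Suppose that $n\in\bM_\alpha$ extends $m\rs\alpha$. To \emph{graft} $n$ on $m$ is to replace the part of $m$ below $\alpha$ by $n$. The result extends both $m$ and $n$. Thus $\bM_\alpha$ is a complete suborder of $\bM$.

Let $G$ be $\bM$-generic. Then $G_\alpha=G\cap\bM_\alpha$ is $\bM_\alpha$-generic, and $A=\{p:(p,\emptyset)\in G\}$ is $\bA$-generic. Define $f_\beta(\xi)$ to be the value of $q(\beta,\xi)$ under $A$, for any $(p,q)\in G$ with $(\beta,\xi)\in\dom q$.

\begin{Lemma}\label{basic}
\begin{enumerate}
\item $|\bM_\alpha|<\kappa$ for $\alpha<\kappa$, and $\bM$ is $\kappa$-c.c. Hence every subset of $\omega_1^V$ in $V[G]$ lies in $V[G_\alpha]$ for some $\alpha<\kappa$.
\item $f_\beta$ maps $\omega_1^V$ onto $[0,1]\cap V[A_{\beta+1}]$.
\item For $\xi<\omega_1^V$, the function $f_\beta\rs\xi$ is a uniform limit of functions in $V$.
\item For $\beta\neq\gamma$ there is $\xi$ with $f_\beta(\xi)=0$ and $f_\gamma(\xi)=1$.
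\end{enumerate}
\end{Lemma}

\begin{proof}
The bound on $|\bM_\alpha|$ is a count of nice names. Given $\kappa$ commitments, the $\Delta$-system lemma provides $\alpha<\kappa$ and two of them that have the same restriction to $\alpha$ and whose supports are disjoint outside $\alpha$. Their union extends both. This proves (1).

The other clauses follow by density. We may put any $\bA_{\beta+1}$-name for an element of $[0,1]$ at one unused place of row $\beta$, because every real is a limit of rationals. We may also fill countably many unused places with zeros.
\end{proof}

\section{Sufficient conditions for fusing commitments}

The union of an increasing $\omega$-sequence of terms need not be a term. We first give a condition under which it is. We then show that the extensions we need can be chosen to satisfy that condition.

\begin{Definition}
Let $F\subseteq\kappa$ be finite and let $\eps>0$. A term $r$ is \emph{$(F,\eps)$-flat} if there is $g\colon\dom r\to[0,1]$ in $V$ such that $\Vdash_{\bA}|r(i)-g(i)|\le\eps$ for every $i\in\dom r$ that lies in a row from $F$.
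\end{Definition}

\begin{Lemma}[{\bf Fusion}]\label{fusion}
Let $q_0,r_0,r_1,\dots$ be terms with pairwise disjoint domains. Let $F_0\subseteq F_1\subseteq\cdots$ be finite sets whose union contains every row used by these terms. If each $r_n$ is $(F_n,2^{-n})$-flat, then $q_0\cup\bigcup_n r_n$ is a term.
\end{Lemma}

\begin{proof}
Choose witnesses $g_n$ to flatness, so that $\langle g_n:n<\omega\rangle\in V$. Work in $V[A]$, and fix a row $\beta$ and any $n$ with $\beta\in F_n$. Row $\beta$ of the term $q_0\cup r_0\cup\dots\cup r_{n-1}$ is within $2^{-n}$ of a function in $V$. Row $\beta$ of $\bigcup_{k\ge n}r_k$ is within $2^{-n}$ of row $\beta$ of $\bigcup_{k\ge n}g_k$, which is in $V$. Since $n$ can be arbitrarily large, the whole row is a uniform limit of functions in $V$.
\end{proof}

For the next two lemmas fix $F$, $\eps$ and a commitment $m=(p,q)$. If $m'=(p',q')$ extends $m$, its \emph{new places} are the elements of $d=\dom q'\setminus\dom q$. We say that $m'$ \emph{follows} a function $g\colon d\to[0,1]$ in $V$ if
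\[
p'\Vdash|q'(i)-g(i)|\le\eps\qquad\text{for every $i\in d$ that lies in a row from $F$.}
\]
Since $F$ is finite, any extension of $m$ can be made to follow some $g$ by enlarging only its Cohen part.

\begin{Lemma}[{\bf Flattening}]\label{flat}
Let $D\subseteq\bM$ be dense and open. There are $p'\supseteq p$ and an $(F,\eps)$-flat term $r$, with domain disjoint from $\dom q$, such that $(p',q\cup r)\in D$.
\end{Lemma}

\begin{proof}
Take $(p',q')\in D$ that extends $m$ and follows some $g$. For a new place $i$ in row $\beta$, let $r(i)$ name $q'(i)$ if $p'\rs(\beta+1)\in A$, and $g(i)$ otherwise. Each row of $r$ is forced to agree throughout with $q'$ or throughout with $g$, so $r$ is a term. The function $g$ witnesses that $r$ is flat. Finally, $(p',q\cup r)$ extends $(p',q')$.
\end{proof}

\begin{Lemma}[{\bf Splitting}]\label{split}
Let $\alpha<\kappa$, and suppose that $m$ forces $\dot b\subseteq\omega_1^V$ and $\dot b\notin V[G_\alpha]$. Then there are an $(F,2\eps)$-flat term $r$ with domain disjoint from $\dom q$, an ordinal $\zeta<\omega_1$, and $p^0,p^1\supseteq p$ such that:
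\begin{itemize}
\item $p^0\rs\alpha=p^1\rs\alpha$;
\item $(p^0,q\cup r)$ and $(p^1,q\cup r)$ decide `$\zeta\in\dot b$' in opposite ways.
\end{itemize}
\end{Lemma}

\begin{proof}
There are $\zeta$ and two extensions of $m$, with the same restriction to $\alpha$, that decide `$\zeta\in\dot b$' in opposite ways. Indeed, suppose not. If $m\in G$, then grafting shows that $\dot b$ evaluates to
\[
\{\zeta:\text{some extension $m'$ of $m$ with $m'\rs\alpha\in G_\alpha$ forces }\zeta\in\dot b\},
\]
and this set is in $V[G_\alpha]$. Fix such a $\zeta$.

A \emph{$\delta$-fork} is a pair $m^0,m^1$ of extensions of $m$ such that:
\begin{itemize}
\item they have the same new places and the same restriction to $\alpha$;
\item they decide `$\zeta\in\dot b$' in opposite ways;
\item they follow functions $g^0,g^1$ with $\|g^0-g^1\|\le\delta$.
\end{itemize}

\emph{There is a $1$-fork.} Take the two extensions found above, and pad them with zeros so that they have the same places. Enlarge the Cohen part of the first so that it follows some $g^0$, and graft its restriction to $\alpha$ on the second. Then do the same with the roles reversed.

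\emph{If there is a $\delta$-fork, there is a $\delta/2$-fork.} Put $g=(g^0+g^1)/2$, and define a commitment $n$ as follows. Below $\alpha$ it agrees with $m^0$ and $m^1$. From $\alpha$ on, it has the Cohen part of $m$, the entries of $q$ at the places of $q$, and the values of $g$ at the new places. Then $n$ extends $m$ and follows $g$. For the rows of $F$ below $\alpha$, this is because the common restriction forces the entries to be within $\eps$ of both $g^0$ and $g^1$.

Choose an extension $n'$ of $n$ that decides `$\zeta\in\dot b$'. After enlarging its Cohen part, we may assume that $n'$ follows $g\cup e$, where $e$ is a function on the places that $n'$ adds to $n$. The decision of $n'$ is opposite to that of $m^j$ for some $j<2$. Graft $n'\rs\alpha$ on $m^j$, and insert the values of $e$ at the places of $\dom e$ in rows $\ge\alpha$. The result extends $m^j$ and follows $g^j\cup e$. It has the same places, and the same restriction to $\alpha$, as $n'$. Since $\|(g\cup e)-(g^j\cup e)\|\le\delta/2$, it forms a $\delta/2$-fork with $n'$.

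By repeating this step we reach an $\eps$-fork $m^0=(p^0,q^0)$, $m^1=(p^1,q^1)$. Enlarge $p^0$ and $p^1$ so that they disagree at some previously unused coordinate $(\alpha,k)$. For a new place $i$ in row $\beta$, let $r(i)$ name
\[
\begin{cases}
q^j(i)&\text{if }p^j\rs(\beta+1)\in A\quad(j=0,1),\\
g^0(i)&\text{if neither holds.}
\end{cases}
\]
For $\beta<\alpha$ the clauses for $j=0$ and $j=1$ coincide. For $\beta\ge\alpha$ they exclude each other. So $r$ is well defined. Each of its rows is forced to agree throughout with one of $q^0,q^1,g^0$, so $r$ is a term. The function $g^0$ witnesses that $r$ is $(F,2\eps)$-flat, and $(p^j,q\cup r)$ extends $m^j$ for $j=0,1$.
\end{proof}

\begin{Lemma}\label{main}
\begin{enumerate}
\item Every $\omega$-sequence of ordinals in $V[G]$ lies in $V[A]$. In particular, $\omega_1$ is preserved.
\item Let $\alpha<\kappa$, and let $b\subseteq\omega_1$ be in $V[G]$. If $b\cap\xi\in V[G_\alpha]$ for every $\xi<\omega_1$, then $b\in V[G_\alpha]$.
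\end{enumerate}
\end{Lemma}

\begin{proof}
In each part we start from a commitment $(p^*,q_0)$. Fix a large $\theta$ and a countable $K\prec H(\theta)$ containing this commitment, $\bM$, and the other relevant objects. Write $K\cap\kappa$ as an increasing union of finite sets $F_n$. We choose terms $q_{n+1}=q_n\cup r_n$ in $K$, where $r_n$ is $(F_n,2^{-n})$-flat. All their places are in $K$, so $q_\omega=\bigcup_nq_n$ is a term by {\bf Fusion}. We also use the following observation.
\begin{itemize}
\item[$(*)$] If $p\in\bA$, then $p\cap K\in K$, and $p$ is compatible with every $p'\in\bA\cap K$ that contains $p\cap K$.
\end{itemize}

(1) Let $(p^*,q_0)$ force that $\dot h$ is an $\omega$-sequence of ordinals. List as $(p_n,k_n)$ all pairs with $p^*\subseteq p_n\in\bA\cap K$ and $k_n<\omega$. At step $n$, apply {\bf Flattening} to $(p_n,q_n)$ inside $K$. This gives $r_n$, a condition $p_n'\supseteq p_n$ in $K$, and an ordinal $v_n$ such that $(p'_n,q_{n+1})\Vdash\dot h(k_n)=v_n$.

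By $(*)$, for each $k$ every extension of $p^*$ is compatible with some $p_n'$ for which $k_n=k$. So if $(p^*,q_\omega)\in G$, then for each $k$ there is $n$ with $k_n=k$ and $p'_n\in A$, and $h(k)=v_n$ for every such $n$. Thus $(p^*,q_\omega)$ forces $\dot h\in V[A]$.

(2) Suppose that $(p^*,q_0)$ forces $\dot b$ to be a counterexample, and put $\xi=K\cap\omega_1$. List as $p_n$ all extensions of $p^*$ in $\bA\cap K$. At step $n$, apply {\bf Splitting} to $(p_n,q_n)$ inside $K$, with $\eps=2^{-n-1}$. This gives $r_n$, an ordinal $\zeta_n<\xi$, and $p_n^0,p_n^1\in K$.

Choose an extension $(p,q)$ of $(p^*,q_\omega)$ and an $\bM_\alpha$-name $\dot y$ such that $(p,q)\Vdash\dot b\cap\xi=\dot y$. Take $n$ with $p_n=p\cap K$. By $(*)$, both $(p\cup p_n^0,q)$ and $(p\cup p_n^1,q)$ are commitments. They extend $(p_n^0,q_{n+1})$ and $(p_n^1,q_{n+1})$ respectively, so they decide `$\zeta_n\in\dot y$' in opposite ways. But they have the same restriction to $\alpha$, and $\dot y$ is an $\bM_\alpha$-name. This is a contradiction.
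\end{proof}

\begin{Theorem}\label{MAIN}
In $V[G]$ we have $\kappa=\aleph_2=2^{\aleph_0}$, and {\bf Blurred family}, {\bf No wide trees} and {\bf No long chains} all hold.
\end{Theorem}

\begin{proof}
Both $\omega_1$ and $\kappa$ are preserved. The cardinals between them are collapsed, by Lemma~\ref{basic}(2). There are $\kappa$ Cohen reals, and there are only $\kappa$ nice names for reals. So $\kappa=\aleph_2=2^{\aleph_0}$.

\medskip\noindent{\bf Blurred family:}
For $\xi<\omega_1$, the set $[0,1]^\xi\cap V$ has size less than $\kappa$, hence at most $\aleph_1$ in $V[G]$. By Lemma~\ref{basic}(3) and (4), the sequence $\langle f_\beta:\beta<\kappa\rangle$ is a blurred Kurepa family.

\medskip\noindent{\bf No wide trees:}
Let $T$ be a tree of height $\omega_1$ with universe $\omega_1$. Then $T\in V[G_\alpha]$ for some $\alpha<\kappa$. Let $b$ be a cofinal branch and let $\xi<\omega_1$. For any sufficiently high $t\in b$ we have $b\cap\xi=\{s\in\xi:s<_Tt\}$, and this set is in $V[G_\alpha]$. By Lemma~\ref{main}(2), $b\in V[G_\alpha]$. That model contains fewer than $\kappa$ subsets of $\omega_1$.

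\medskip\noindent{\bf No long chains:}
We may assume that the linear order has universe $\omega_1$. Suppose that $m^*\in\bM_\alpha$ forces that the $\bM_\alpha$-name $\dot\prec$ is a strict linear order of $\omega_1$, and that $\langle\dot h_\gamma:\gamma<\kappa\rangle$ is a long chain for it. By Lemma~\ref{main}(1), for each $\gamma$ there are an extension $m_\gamma=(p_\gamma,q_\gamma)$ of $m^*$ and a nice $\bA$-name $\dot k_\gamma$ such that $m_\gamma\Vdash\dot h_\gamma=\dot k_\gamma$. Let $S_\gamma\subseteq\kappa$ be countable and contain the support of $m_\gamma$ and all first coordinates mentioned in $\dot k_\gamma$.

Apply the $\Delta$-system lemma, increase $\alpha$ beyond the root, and count. We obtain $\gamma<\gamma'$ such that:
\begin{itemize}
\item $S_\gamma\cap S_{\gamma'}=S_\gamma\cap\alpha=S_{\gamma'}\cap\alpha$;
\item $m_\gamma\rs\alpha=m_{\gamma'}\rs\alpha$;
\item an order isomorphism $S_\gamma\to S_{\gamma'}$ carries $p_\gamma,\dot k_\gamma$ to $p_{\gamma'},\dot k_{\gamma'}$.
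\end{itemize}
The union $m$ of $m_\gamma$ and $m_{\gamma'}$ forces that $\dot k_\gamma$ is eventually $\dot\prec$-below $\dot k_{\gamma'}$.

Let $\bM^-$ consist of the commitments whose terms have no rows $\ge\alpha$. It is the product of $\bM_\alpha$ with the Cohen forcing on $(\kappa\setminus\alpha)\times\omega$. Deleting the rows $\ge\alpha$ is a projection of $\bM$ onto $\bM^-$, because these rows can be put back on any extension. The statement forced by $m$ mentions only $\bM^-$-names, so the image $m^-$ of $m$ forces it in $\bM^-$.

Now exchange the Cohen coordinates in $S_\gamma\setminus\alpha$ with the corresponding ones in $S_{\gamma'}\setminus\alpha$. This automorphism of $\bM^-$ fixes $m^-$ and $\dot\prec$, and it exchanges $\dot k_\gamma$ with $\dot k_{\gamma'}$. So $m^-$ also forces that $\dot k_{\gamma'}$ is eventually below $\dot k_\gamma$. This is a contradiction.
\end{proof}

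\section{Applications I -- Is there a completeness theorem for models of size continuum?}

\subsection{Compactness and axiomatizability}\label{logic}

Work in $V[G]$. Statement~1 of Theorem~A follows from Theorem~\ref{MAIN} and Proposition~\ref{standard}. We derive the other three statements from it.

Add a constant $d$, and consider the theory
\[
\{\Psi,\ N(d)\}\cup\{d\ne\underline k:k<\omega\},
\]
where $\underline k$ is the $k$th numeral of $N$. Each finite subset has an $(\aleph_2,\aleph_1)$-model, and the whole theory has none. This is statement~2.

Next let $\Psi^*$ be the sentence $\Psi\wedge Q_2x\,(x=x)\wedge\neg Q_2x\,U(x)$. By (b), every model $M$ of $\Psi$ satisfies $|M|\le|U|^+$. So the models of $\Psi^*$ are exactly the $(\aleph_2,\aleph_1)$-models of $\Psi$. Replacing $\Psi$ by $\Psi^*$ in the theory above gives statement~3.

Finally, let $\vartheta$ be a sentence of arithmetic with one additional predicate $X$, and let $\vartheta^N$ be its relativization to $N$. Then $\forall X\,\vartheta$ is true in the natural numbers if and only if $\Psi^*\to\vartheta^N$ is valid. This is statement~4.

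\subsection{Omitting types and atomic models}

In $V[G]$, the existence problem for atomic models of size continuum, which is central to \cite{BL}, is a special case of a first order two-cardinal problem.

\begin{Corollary}
The following holds in $V[G]$. For every sentence $\Phi$ of $L_{\omega_1,\omega}$ there is a countable first order theory $T_\Phi$, in a larger vocabulary, such that the models of $\Phi$ of size continuum are exactly the reducts of the $(2^{\aleph_0},\aleph_1)$-models of $T_\Phi$. In particular, this applies to the atomic models of a countable complete theory.
\end{Corollary}

\begin{proof}
As in \cite[\S3.3]{BL}, the models of $\Phi$ are the reducts of the models of a countable theory $T$ that omit a type $\{\delta_k(w):k<\omega\}$. Make the vocabularies of $T$ and $\Psi$ disjoint, and add a function symbol $o$. Let $T_\Phi$ consist of $T$, $\Psi$, the sentence $\forall w\,N(o(w))$, and the sentences $\forall w\,(o(w)=\underline k\to\neg\delta_k(w))$ for $k<\omega$.

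Since $N$ is standard, every $(\aleph_2,\aleph_1)$-model of $T_\Phi$ omits the type. Conversely, every model of $T$ of size $\aleph_2$ that omits the type expands to an $(\aleph_2,\aleph_1)$-model of $T_\Phi$.
\end{proof}

\subsection{Is the inaccessible necessary?}

It is, by a familiar argument. We use the following combination of Keisler's completeness theorem \cite{Ke}, Fuhrken's reduction \cite{Fu} and Chang's theorem \cite{Ch}.

\begin{Fact}\label{CH}
Keisler's recursive, finitary proof system for $L(Q)$ is sound when $Q$ is read as $Q_2$. Under the continuum hypothesis, every countable theory that is consistent in this system has a model in which $Q$ is read as $Q_2$.
\end{Fact}

\begin{Proposition}
If $\omega_2$ is not inaccessible in $L$, then statements 1--4 of Theorem~A all fail.
\end{Proposition}

\begin{proof}
We have $\omega_2=(\lambda^+)^L$ for some ordinal $\lambda$ of size $\aleph_1$. Let $T$ be a countable consistent theory of $L(Q)$. Choose $B\subseteq\omega_1$ coding $T$, a surjection of $\omega_1$ onto $\lambda$, and an enumeration of each countable ordinal. Then $L[B]$ computes $\omega_1$ and $\omega_2$ correctly, and it satisfies the continuum hypothesis. By Fact~\ref{CH}, $T$ has a model in $L[B]$ with $Q$ read as $Q_2$. This remains a model in $V$.

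So for countable theories of $L(Q_2)$, satisfiability is the same as consistency. Hence statements 3 and 4 fail. A countable first order theory in a vocabulary containing $U$ has an $(\aleph_2,\aleph_1)$-model if and only if it is satisfiable together with $Q_2x\,(x=x)$, $\neg Q_2x\,U(x)$, and the assertion that a new linear order satisfies (b). So statement~2 fails, and therefore so does statement~1.
\end{proof}

This completes the proof of Theorem~A.

\section{Applications II -- Other values of the continuum}

Fix a regular uncountable $\mu$. The fusion of Section~5 has length $\omega$, which is too short when $\mu>\aleph_1$. We therefore blur a different object.

A \emph{special tree} is a tree of height $\mu^+$, with levels of size at most $\mu$, together with a coloring by elements of $\mu$ that is injective on chains. Such a tree has no cofinal branch. Our plan of adding an object by initial segments and then threading it is the usual one for square sequences; see \cite{CFM}.

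\subsection{Blurred enumerations}

We consider bounded real functions on $\mu^+\times\mu$, viewed as matrices with $\mu^+$ rows and $\mu$ columns. The \emph{cut} $f\rs\gamma$ agrees with $f$ in the rows below $\gamma$ and is zero elsewhere. Bars denote uniform closure.

\begin{Definition}\label{BE}
A \emph{blurred enumeration} of $I\subseteq\mu^+$ is a $[0,1]$-valued matrix that vanishes in the rows outside $I$, has an entry $1$ in each row from $I$, and has at most one nonzero entry in each column.

The principle ${\bf BE}_\mu$ says that there are blurred enumerations $f_\beta$ of the ordinals $\beta<\mu^+$ such that, for each $\gamma<\mu^+$, the set $\{f_\beta\rs\gamma:\beta<\mu^+\}$ lies in the closure of a set of size $\mu$.
\end{Definition}

\begin{Proposition}\label{standard2}
If ${\bf BE}_\mu$ holds and there is no special tree, then statements 1--4 hold for $(\mu^+,\mu)$ and the corresponding quantifier.
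\end{Proposition}

\begin{proof}
Keep axioms (a) and (b), and replace (c)--(e) by the following. The function $g(n,x,y,u)$ takes values in $N$, and $c(n,x,z)$ takes values in $U$.
\begin{enumerate}
\item[(c$'$)] If $y<x$, then for each $n$ there is $u$ with $g(n,x,y,u)=n$.
\item[(d$'$)] For all $n,x,u$, there is at most one $y<x$ with $g(n,x,y,u)\ne0$.
\item[(e$'$)] If $y\le z<x,x'$ and $c(n,x,z)=c(n,x',z)$, then for every $u$ we have $|g(n,x,y,u)-g(n,x',y,u)|\le1$.
\end{enumerate}
To get a $(\mu^+,\mu)$-model, put $g(n,\beta,\xi,i)=\lfloor nf_\beta(\xi,i)\rfloor$. Let $c(n,\beta,\zeta)$ be the index, in the given set of size $\mu$, of a point within $1/(2n+2)$ of $f_\beta\rs(\zeta+1)$.

Suppose that some $(\mu^+,\mu)$-model has a nonstandard $n$. For $z<x$ put
\[
R_x^z=\{(y,u):y\le z\text{ and $g(n,x,y,u)$ is nonstandard}\}.
\]
By (e$'$), for each $z$ there are at most $\mu$ such sets. Let $z$ run through a cofinal sequence of order type $\mu^+$. The sets $R^z_x$, ordered by restriction, form a tree of height $\mu^+$. Color the node $R_x^z$ by some $u$ with $(z,u)\in R_x^z$, which exists by (c$'$). By (d$'$) this coloring is injective on chains, so we have a special tree. This contradiction proves statement~1. The other statements follow as in Subsection~\ref{logic}.
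\end{proof}

\subsection{Adding and threading}

Partition $\mu$ into \emph{blocks} $B_\eta$ $(\eta<\mu)$ of size $\mu$, and fix bijections $\mu\to B_\eta$. The \emph{shift} $\sigma_\eta$ moves the columns of a matrix into $B_\eta$ along this bijection, and puts zeros elsewhere.

A condition of $\bS$ is a pair $s=(\gamma_s,D_s)$ such that:
\begin{itemize}
\item $\gamma_s<\mu^+$;
\item $D_s$ is a rational vector space of at most $\mu$ matrices, all vanishing from row $\gamma_s$ on;
\item $D_s$ is closed under cuts and shifts, and contains a blurred enumeration of $\gamma_s$.
\end{itemize}
We say that $s'$ extends $s$ if $\gamma_{s'}\ge\gamma_s$, $D_{s'}\supseteq D_s$, and $f\rs\gamma_s\in\overline{D_s}$ for all $f\in D_{s'}$.

\begin{Lemma}\label{bound}
Let $C\subseteq\bS$ be directed and of size at most $\mu$, and let $\gamma<\mu^+$ be at least every $\gamma_s$ with $s\in C$. Let $E$ be a nonempty set of at most $\mu$ blurred enumerations of $\gamma$, such that $f\rs\gamma_s\in\overline{D_s}$ for all $f\in E$ and $s\in C$. Then $C$ has a common extension $(\gamma,D)$ with $E\subseteq D$.
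\end{Lemma}

\begin{proof}
Close $E\cup\bigcup_{s\in C}D_s$ under rational linear combinations, cuts and shifts. For each $s\in C$, the property $f\rs\gamma_s\in\overline{D_s}$ holds for the generators and is preserved by these operations.
\end{proof}

Any $s$ has an extension of any given height $\gamma>\gamma_s$. To see this, apply the lemma to $\sigma_0f+\sigma_1g$, where $f\in D_s$ is a blurred enumeration of $\gamma_s$ and $g$ is a blurred enumeration of $[\gamma_s,\gamma)$.

Let $S$ be $\bS$-generic. Put $E_S=\bigcup_{s\in S}\overline{D_s}$, with the closures taken in the ground model. This set is closed under linear combinations with ground model real coefficients, under cuts, and under shifts.

A \emph{thread} of \emph{shape} $(\alpha,\eta)\in\mu^+\times\mu$ is a blurred enumeration $f\in E_S$ of $\alpha$ that vanishes outside the blocks below $\eta$. The shape is part of the thread. To extend it to a shape $(\alpha',\eta')$, where $\alpha'\ge\alpha$ and $\eta'\ge\eta$, we add a \emph{tail}. A tail is a blurred enumeration $h\in E_S$ of $[\alpha,\alpha')$ that vanishes outside the blocks indexed by $[\eta,\eta')$. Using cuts and shifts, we can find a tail whenever $\eta'>\eta$. Note that the same tail can be added to every thread of shape $(\alpha,\eta)$. Let $\bT$ be the forcing of threads.

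Let $\bW$ consist of the pairs $(s,f)$ in which $f\in\overline{D_s}$ is a thread of some shape $(\gamma_s,\eta)$. This set is dense in $\bS*\dot\bT$. By Lemma~\ref{bound}, applied to the union of the threads, every increasing sequence in $\bW$ of length less than $\mu$ has a common extension in $\bW$. For a sequence of length $\mu$, the same lemma gives a common extension of the first coordinates in $\bS$.

It follows that $\bS$ adds no new $\mu$-sequences of ordinals, and that $\bS$ forces ${\bf BE}_\mu$. On the other hand, $\bW$ collapses $\mu^+$, since the union of the generic threads is a blurred enumeration of $\mu^+$.

The next proof combines Silver's perfect tree argument with connectedness.

\begin{Lemma}\label{branch}
Assume $2^{\aleph_0}>\mu$. In $V[S]$, the forcing $\bT$ adds no new cofinal branch to any tree of height $\mu^+$ whose levels have size at most $\mu$.
\end{Lemma}

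\begin{proof}
Suppose that $(s_0,f_0)\in\bW$ forces that $\dot b$ is such a branch.

\medskip\noindent{\bf Claim.} Work in $V[S]$, where $s_0\in S$. Let $f$ extend $f_0$, and let $\eps>0$ and $\rho<\mu^+$. There are tails $h^0,h^1$ leading to one shape $(\alpha',\eta')$, with $\alpha'\ge\rho$ and $\|h^0-h^1\|\le\eps$, such that $f+h^0$ and $f+h^1$ force different nodes of some level into $\dot b$.

\medskip
Let $f$ have shape $(\alpha,\eta)$. Since $\dot b$ is new, there are tails $k^0,k^1$ that force different nodes of some level $\zeta$. We may assume that they lead to the same shape $(\alpha_1,\eta_1)$, with $\alpha_1\ge\rho$. Let $k\in E_S$ be a blurred enumeration of $[\alpha,\alpha_1)$ inside the block $B_{\eta_1}$. Every rational point of the polygonal path
\[
k^0,\quad k^0+k,\quad k,\quad k+k^1,\quad k^1
\]
is a tail leading to the shape $(\alpha_1,\eta_1+1)$. Choose finitely many such points, from $k^0$ to $k^1$, with consecutive ones within $\eps$ of each other. In finitely many steps, find one further tail whose addition makes all the corresponding threads decide level $\zeta$. The first and last decisions differ, so two consecutive decisions differ. This proves the Claim.

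Now work in $V$. List $2^{<\omega}$ as $\langle\tau_j:j<\omega\rangle$ in order of length. For $x\in2^\omega$, let $x[j]=1$ if $x$ extends $\tau_j{}^\frown1$, and let $x[j]=0$ otherwise. We choose an increasing sequence of conditions $s_j$, and successive pairs of tails $h_j^0,h_j^1$.

At step $j$, the thread $f_0+\sum_{i<j}h_i^{x[i]}$ is the same for all $x$ extending $\tau_j$. Apply the Claim to this thread, with $\eps=2^{-j}$ and $\rho=\gamma_{s_j}$. Let $s_{j+1}$ decide the resulting tails $h_j^0,h_j^1$, their shape $(\alpha_j,\eta_j)$, and the level $\zeta_j$. We arrange that $\gamma_{s_{j+1}}\ge\alpha_j$ and $h^0_j,h^1_j\in\overline{D_{s_{j+1}}}$.

Put $f_x=f_0+\sum_jh_j^{x[j]}$. This is a blurred enumeration of $\sup_j\alpha_j=\sup_j\gamma_{s_j}$, and $f_x\rs\gamma_{s_j}\in\overline{D_{s_j}}$ for every $j$. The map $x\mapsto f_x$ is continuous for the supremum norm. Apply Lemma~\ref{bound} to the countably many $f_x$ with $x$ eventually zero. We get a common extension $s$ of the $s_j$ such that \emph{every} $f_x$ lies in $\overline{D_s}$.

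If $s\in S$, then each $f_x$ is a thread, and it has an extension that decides the node of $\dot b$ at level $\sup_j\zeta_j$. If $x$ and $y$ split at $\tau_j$, then the nodes obtained for $x$ and $y$ have different predecessors at level $\zeta_j$. So level $\sup_j\zeta_j$ has at least $2^{\aleph_0}>\mu$ nodes. This is a contradiction.
\end{proof}

\subsection{Removing the special trees}

Let $\kappa>\mu$ be Mahlo. We use a mixed support iteration in the style of \cite{Mi,Kr}. For $\alpha\le\kappa$, a condition in $\bP_\alpha$ is a pair $(p,q)$ such that:
\begin{itemize}
\item $p\in\bA_\alpha$, and $\dom q$ is a subset of $\alpha$ of size less than $\mu$;
\item each $q(\beta)$ is a nice $\bP_\beta$-name for an element of $\bW$, as defined in the extension by $\bP_\beta$.
\end{itemize}
The pair $(p',q')$ extends $(p,q)$ if $p'\supseteq p$, $\dom q'\supseteq\dom q$, and for each $\beta\in\dom q$ the restriction $(p',q')\rs\beta$ forces that $q'(\beta)$ extends $q(\beta)$. Missing coordinates of $q$ are read as the trivial condition.

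The conditions $(\emptyset,q)$ form an order that is closed under increasing sequences of length less than $\mu$. If $(p',q')$ extends $(p,q)$, let $q''(\beta)$ name $q'(\beta)$ if $p'\rs\beta\in A$, and $q(\beta)$ otherwise. By induction on the coordinates, $(\emptyset,q'')$ extends $(\emptyset,q)$, and $(p',q'')$ is equivalent to $(p',q')$. Thus $\bP_\alpha$ is a projection of the product of $\bA_\alpha$ with that closed order. By Easton's lemma it preserves the cardinals up to $\mu$ and the regularity of $\mu$.

Let $\delta\in(\mu,\kappa]$ be inaccessible. Then $\bP_\delta\subseteq V_\delta$, and $\bP_\delta$ is $\delta$-c.c.\ by the $\Delta$-system lemma. Each stage adds a Cohen real and collapses the current $\mu^+$. So $\bP_\delta$ forces $\delta=\mu^+=2^{\aleph_0}$.

Let $G$ now be $\bP_\kappa$-generic. For $\delta<\kappa$, let $\bP_\delta^+$ consist of the conditions with $p\in\bA_\delta$ and $\dom q\subseteq\delta+1$. This is $\bP_\delta*\dot\bW$, and we write $G_\delta^+$ for its generic filter.

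\begin{Lemma}\label{approx}
If $b\in V[G]$ is a subset of $\delta\times\mu$, and $b\cap x\in V[G_\delta^+]$ for every countable $x\in V$, then $b\in V[G_\delta^+]$.
\end{Lemma}

\begin{proof}
Suppose that $(p,q)$ forces $\dot b\notin V[G^+_\delta]$. As in the first paragraph of the proof of Lemma~\ref{split}, there are extensions $(p^0,q^0)$ and $(p^1,q^1)$ with the same restriction to $\bP_\delta^+$ that decide some statement `$\zeta\in\dot b$' in opposite ways. Make $p^0$ and $p^1$ disagree at an unused coordinate $(\delta,k)$. Let $q'(\beta)$ name $q^j(\beta)$ if $p^j\rs\beta\in A$, and $q(\beta)$ if neither holds. The two clauses coincide for $\beta\le\delta$, and they exclude each other for $\beta>\delta$. Then $(\emptyset,q')$ extends $(\emptyset,q)$, and $(p^j,q')$ extends $(p^j,q^j)$.

Now follow the proof of Lemma~\ref{main}(2), with three changes. Use the step just described in place of {\bf Splitting}, use closure under $\omega$-sequences in place of {\bf Fusion}, and use $x=K\cap(\delta\times\mu)$ in place of $\xi$.
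\end{proof}

\begin{proof}[Proof of Theorem B]
Force over $V[G]$ with $\bS$. In the extension, $\kappa=\mu^+=2^{\aleph_0}$ and ${\bf BE}_\mu$ holds. By Proposition~\ref{standard2}, it remains to show that there is no special tree.

Suppose that $(m,\dot s_0)\in\bP_\kappa*\dot\bS$ forces that $\dot T$ is a special tree. We may assume that level $\zeta$ is contained in $\{\zeta\}\times\mu$. Write $\dot T\rs\zeta$ for the first $\zeta$ levels, together with their order and their colors.

Recall that $\bS$ adds no $\mu$-sequences and that $\bP_\kappa$ is $\kappa$-c.c. So to each $\bP_\kappa$-name $\dot s\in V_\kappa$ and each $\zeta<\kappa$ we can assign names $\dot s',\dot z\in V_\kappa$ such that $m$ forces:
\begin{quote}
if $\dot s\in\bS$ extends $\dot s_0$, then $\dot s'\in\bS$ extends $\dot s$ and forces $\dot T\rs\zeta=\dot z$.
\end{quote}
Since $\kappa$ is Mahlo, there is an inaccessible $\delta\in(\mu,\kappa)$ such that $V_\delta$ contains $m$ and $\dot s_0$ and is closed under this assignment.

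Stage $\delta$ of the iteration adds a generic $S_\delta*H$ for $(\bS*\dot\bT)^{V[G_\delta]}$. Since $m\in\bP_\delta$, we may choose $G$ so that $m\in G$ and $s_0\in S_\delta$.

The forcing $\bS^{V[G_\delta]}$ consists of the conditions of $\bS^{V[G]}$ that have names in $V_\delta$, with the same order. Evaluate the assignment, restricted to $V_\delta$, in $V[G_\delta]$. For each $\zeta<\delta$, the conditions $s'$ assigned with $\zeta$ are dense among the extensions of $s_0$ in $\bS^{V[G_\delta]}$. So $S_\delta$ contains one of them. The corresponding values $z$ cohere, because $S_\delta$ is directed. Their union $T^*$ is a special tree in $V[G_\delta][S_\delta]$, where $\delta=\mu^+$. In particular, $T^*$ has no cofinal branch in that model.

In $V[G]$, the set $S_\delta$ has size $\mu$. The union of the threads in $H$ is a blurred enumeration of $\delta$, and its cut at $\gamma_s$ lies in $\overline{D_s}$ for every $s\in S_\delta$. By Lemma~\ref{bound}, $S_\delta$ has a common extension $s^*\in\bS^{V[G]}$. This condition forces $\dot T\rs\delta=T^*$. Extend $s^*$ to decide the set of predecessors of some node at level $\delta$. We obtain a cofinal branch $b$ of $T^*$ in $V[G]$.

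If $x\in V$ is countable, then $x$ meets only boundedly many levels of $T^*$. So $b\cap x$ is determined by a single node of $b$, and it lies in $V[G_\delta^+]$. By Lemma~\ref{approx}, $b\in V[G_\delta^+]=V[G_\delta][S_\delta][H]$. By Lemma~\ref{branch}, applied in $V[G_\delta]$, we get $b\in V[G_\delta][S_\delta]$. This is a contradiction.
\end{proof}

We do not know whether an inaccessible suffices in Theorem~B when $\mu>\aleph_1$.

\end{document}
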